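\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ld}{\mathcal L}
\newcommand{\cc}{\curvearrowright}
\newcommand{\eps}{\varepsilon}

\title{Expansive Principal Algebraic Actions of Free Groups Are Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a nonabelian free group and let $f\in M_n(\Z(G))$ be invertible in $M_n(\ell^1(G))$. We prove that the action of $G$ on the Pontryagin dual of $\Z(G)^{\oplus n}/\Z(G)^{\oplus n}f$, with Haar measure, is isomorphic to a Bernoulli shift. Its base entropy is the logarithm of the Fuglede--Kadison determinant of $f$, so this determinant classifies these actions. No dominance, positivity or order condition is imposed on $f$. This settles the Bernoulli problem for expansive principal algebraic actions in the case of free groups. The proof deforms the Cayley tree into finite graphs inside the orbit equivalence relation of an auxiliary action, and then eliminates the auxiliary action.
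\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to determine the expansive principal algebraic actions of free groups up to measure-theoretic isomorphism. For a countable group $G$ and $f\in M_n(\Z(G))$, let $X_f$ be the Pontryagin dual of $\Z(G)^{\oplus n}/\Z(G)^{\oplus n}f$. The group $G$ acts on $X_f$ by automorphisms and preserves the Haar measure $m_{X_f}$. The action is expansive exactly when $f$ is invertible in $M_n(\ell^1(G))$ \cite{DS,ChungLi}. If in addition $G$ is sofic, the entropy is $\log\det f$, where $\det$ is the Fuglede--Kadison determinant \cite{BowExp,HayesFK}.

For $G=\Z^d$, an algebraic action with completely positive entropy is Bernoulli, by Rudolph--Schmidt \cite{RS}. Hayes used a product formula for outer Pinsker factors to prove that $G\cc(X_f,m_{X_f})$ has completely positive entropy whenever $G$ is sofic and $f$ is invertible on $\ell^2(G)^{\oplus n}$ \cite[Corollary 1.5]{Hayes}. He presented this as evidence for a positive answer to an older question: is this action Bernoulli whenever $f$ is invertible in $M_n(\ell^1(G))$? For nonamenable groups there is a wide gap between the two properties. The theory of Ornstein and Weiss \cite{OW} is not available, and even an algebraic factor of a Bernoulli shift can fail to be Bernoulli \cite{Popa}.

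Earlier positive results for nonamenable groups come from explicit digit expansions. Lind and Schmidt \cite{LS} proved that $X_f$ is Bernoulli for $f=3-a-b$ on the free group $\langle a,b\rangle$, and for some similar elements. Hayes \cite{HayesHarm} constructed factor maps from Bernoulli shifts onto $X_f$ for elements with a dominant coefficient in an extreme position for an invariant order. Li and Liu \cite{LiLiu} proved that these maps are isomorphisms in the expansive case, and treated positively row lopsided matrices. In all these examples $\det f$ is an integer, which counts the digits. Li and Liu point out that the question for a general $\ell^1$-invertible element remains open. We answer it for free groups.

\begin{thm}\label{T:main}
Let $G$ be a nonabelian free group, and let $f\in M_n(\Z(G))$ be invertible in $M_n(\ell^1(G))$. Then $G\cc(X_f,m_{X_f})$ is isomorphic to the Bernoulli shift with base entropy $\log\det f$.
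\end{thm}

We allow the one-point Bernoulli shift, which occurs when $f$ is invertible over $\Z(G)$. For an example with no dominant coefficient, take $f=4(a^2-a-1)+b+b^{-1}$. It is invertible because $\|(a^2-a-1)^{-1}\|_1=1+2/\sqrt5<2$.

\begin{cor}\label{C:class}
Let $G$ be a nonabelian free group, and let $f,f'$ be square matrices over $\Z(G)$ which are invertible over $\ell^1(G)$.
\begin{enumerate}[(i)]
\item The actions $G\cc(X_f,m_{X_f})$ and $G\cc(X_{f'},m_{X_{f'}})$ are isomorphic if and only if $\det f=\det f'$.
\item The Rokhlin entropy of $G\cc(X_f,m_{X_f})$ is $\log\det f$.
\end{enumerate}
\end{cor}

Part (ii) answers, for these actions, a question in Bowen's survey \cite[Section 3.4.3]{BowEx}. The theorem also passes to larger groups.

\begin{cor}\label{C:coind}
The conclusion of Theorem \ref{T:main} holds for any countable group $G$, provided the entries of $f$ are supported in a nonabelian free subgroup.
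\end{cor}

We do not settle the question for arbitrary groups, nor for matrices which are only invertible on $\ell^2$. Both the tree and the summability of $f^{-1}$ are used in an essential way.

Let us describe the proof. At first we allow ourselves two resources. One is a \emph{key}: an auxiliary action on which all our maps may depend. The other is a small Bernoulli shift, which we borrow and later return. With these we can change the equations defining $X_f$ at a sparse set of sites. Each change adds entropy to the borrowed shift or removes entropy from it, according to the change in the determinant. We then rewire the Cayley tree, a sparse set of edges at a time, until all its components are finite. Large neighborhoods keep their appearance throughout, so the determinant hardly moves and an arbitrarily small loan suffices. At the end the system is a product of finite groups, and is Bernoulli relative to the key.

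It remains to remove the two resources. The loan can be taken from $X_f$ itself, by an exact splitting which comes from the multilinearity of the determinant. The key is harder to remove. We show that it can be read, with small error, from the occurrences of a rare pattern in the point of $X_f$. Here nonamenability helps, because a process of tiny entropy can generate the whole key. A Baire category argument then gives an isomorphism which uses no key.

Several tools have a history. Applying Thouvenot's relative theory \cite{Th} along an amenable subrelation is the method of \cite{BowOrn,BHI,Seward}. The proof of Lemma \ref{L:causal} is related to Kalikow's random Markov processes \cite{Kal}, and the reuse of borrowed randomness resembles ``bits back'' coding \cite{HvC}. The finite graphs come from Bowen's argument with rational weights \cite{BowPer}. Lemma \ref{L:split} is an infinite-dimensional form of Beatty's theorem on complementary sequences; related finite-dimensional tilings appear in \cite{McD,DM}. The category argument follows Burton--Rothstein \cite{BR}.

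The paper is organized as follows. Section \ref{S:prelim} gives a criterion for an extension to become Bernoulli after a small loan. Section \ref{S:deform} carries out the rewiring. Section \ref{S:split} removes the loan. Section \ref{S:marker} constructs the rare pattern and the key it generates. Section \ref{S:proof} proves Theorem \ref{T:main} and its corollaries.

\section{Preliminaries on Bernoulli Extensions}\label{S:prelim}

Until Section \ref{S:apps}, $G$ is free on a finite set $\Sigma$ containing distinct elements $s_1,s_2$. We put $d(i,j)=|i^{-1}j|$ and fix a left-invariant total order $<$ on $G$. Elements of $G$ used as indices are called \emph{sites}. A set is \emph{$R$-separated} if distinct points of it are at distance greater than $R$.

\subsection{Systems and matrices}

Write $B_t$ for a Bernoulli shift of $G$ with base entropy $t\in[0,\infty)$. We use the following known facts.
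\begin{itemize}
\item The isomorphism class of $B_t$ depends only on $t$ \cite{Orn,Stepin}. So $\prod_kB_{t_k}\cong B_{\sum t_k}$ when the sum is finite.
\item If $B_t\cong B_{t'}$, then $t=t'$ \cite{BowF}.
\item Every nontrivial Bernoulli shift of $G$ factors onto every other one \cite{BowWI}.
\end{itemize}

A \emph{system} is a nontrivial factor of a Bernoulli shift of $G$. A system is mixing, so it is essentially free and $s_1$ acts ergodically on it. We write $\cong_Y$ for an isomorphism commuting with the factor maps onto $Y$. An object \emph{over} a system $Y$ is a measurable, equivariant function of $y\in Y$. A set $S\subseteq G$ over $Y$ has \emph{density} $\delta(S)=\PP(e\in S)$. A graph on $G$ over $Y$ of bounded degree has a proper coloring over $Y$ with finitely many colors \cite{KST}. By subdividing, we may make the color classes have arbitrarily small density.

\begin{lem}\label{L:indep}
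Let $Y$ be a system and $(p_i)_{i\in G}$ a family over $Y$ of probability vectors on a finite set. Form $Z$ by giving the sites labels which are independent given $y$, with laws $p_i$. Then $Z\cong_YY\times B_H$, where $H=\E H(p_e)$.
\end{lem}

\begin{proof}
The labels on $\langle s_1\rangle$ define an extension of the ergodic transformation $s_1$ of $Y$. It has relative entropy $H$ and is relatively very weak Bernoulli, by conditional independence. Thouvenot's theorem \cite{Th,Kieffer} says that such an extension is isomorphic over $Y$ to the product of $Y$ with a Bernoulli automorphism of entropy $H$; see also the treatment of inhomogeneous Bernoulli shifts in \cite{BHI}. Apply the translates of this isomorphism on all cosets $g\langle s_1\rangle$.
\end{proof}

Put $I=G\times\{1,\dots,n\}$ and $\T=\R/\Z$. For a real $I\times I$ matrix $M$ over $Y$, let $\|M\|$ be the essential supremum of its absolute row and column sums. Matrices of finite norm form a Banach $*$-algebra, and ``invertible'' refers to this algebra. It is contained in the finite von Neumann algebra $M_n(L^\infty(Y)\rtimes G)$, with trace $\tau(M)=\E\sum_lM((e,l),(e,l))$. For invertible $M$ put
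\[\Ld(M)=\tfrac12\tau(\log M^*M).\]
By \cite{FK}, $\Ld(MM')=\Ld(M)+\Ld(M')$, and $\Ld(1+N)=\sum_{k\geq1}(-1)^{k-1}\tau(N^k)/k$ when $\|N\|<1$. If $M$ is block diagonal with finite blocks, $\Ld(M)$ is the mean of $\log|\det|$ of the blocks per site. If $M$ agrees with the identity outside a set $Q$ of rows, then $M$ is block triangular, so
\begin{equation}\label{E:corner}
(M_{QQ})^{-1}=(M^{-1})_{QQ},\qquad \Ld(M)=\Ld(M_{QQ}),\qquad|\Ld(M)|\leq\tau(1_Q)\log\max\|M^{\pm1}\|.
\end{equation}

Call $M$ \emph{integral} if it is invertible and has integer entries. Then $X_M$ denotes the extension of $Y$ whose fiber is the group $\{x\in\T^I:Mx=0\}$ with Haar measure. Let $\{\zeta\}\in[0,1)^I$ be the lift of $\zeta\in\T^I$. The map
\[r_M(\zeta)=\zeta-M^{-1}\{M\zeta\}\]
takes $\T^I$ onto the fiber and commutes with translations by the fiber. It therefore takes Haar measure to Haar measure. In particular $X_M$ is a system.

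The matrix of $f$ is $A((i,k),(j,l))=\widehat{f_{kl}}(i^{-1}j)$. It is integral, $X_A=Y\times X_f$, and $\Ld(A)=\log\det f$.

\subsection{Causal extensions}

Let $S$ be a set over a system $Y$, and let $L$ be a finite set. Given $y$, let $(w_i)_{i\in S}$ be independent, each uniform in a finite-dimensional unit cube. We write $|J|$ for the Lebesgue measure of a subset of such a cube.

\begin{defn}
A \emph{causal rule} is a family over $Y$ of Borel functions $F_i(w,m)\in L$, where $i\in S$, $w$ is in the $i$th cube and $m\in L^S$, with two properties.
\begin{enumerate}[(a)]
\item $F_i(w,m)$ depends on $m$ only through $(m_j)_{j<i}$.
\item There are $\gamma_{ij}\geq0$ over $Y$, with $\sum_j\gamma_{ij}\leq1/2$, such that for all $m\in L^S$ and $D\subseteq S$,
\[\big|\{w:F_i(w,\cdot)\text{ is not constant on }\{m':m'=m\text{ off }D\}\}\big|\leq\sum_{j\in D}\gamma_{ij}.\]
\end{enumerate}
We also allow the reversed order in (a).
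\end{defn}

\begin{lem}\label{L:causal}
For a causal rule, the equations $m_i=F_i(w_i,m)$ almost surely have exactly one solution $m$. Let $Z$ be the system $(y,m)$, and put
\[J_i=\{w:F_i(w,m)=m_i\},\qquad H=-\E[1_S(e)\log|J_e|].\]
Then $Z\times B_{t-H}\cong_YY\times B_t$ for every $t\geq\delta(S)\log(4|L|)$.
\end{lem}

\begin{proof}
We decide the labels in rounds $k=1,2,\dots$. An undecided site $i$ receives the value $a$ in round $k$ if $F_i(w_i,m')=a$ for all $m'$ which agree with the values decided in earlier rounds. Let $\rho_i$ be the round in which $i$ is decided. By induction, what happens at $i$ depends only on $y$ and $(w_j)_{j\leq i}$. So (b) gives
\[\PP(\rho_i>k\mid y)\leq\sum_j\gamma_{ij}\PP(\rho_j>k-1\mid y)\leq2^{-k}.\]
Thus every site is decided, and the decided values form a solution. By induction on the round, any solution agrees with them.

We claim that, given $(y,m)$, the $w_i$ are independent and uniform on the sets $J_i$. Fix $i$, and condition on $y$ and $(w_j)_{j\ne i}$. The partition of the cube according to the value of $F_i(\cdot,m)$ is then known. Moving $w_i$ within one cell leaves a solution a solution, so by uniqueness $m$ is almost surely constant on each cell. Hence $w_i$ is uniform on $J_i$ given $y$, $m$ and $(w_j)_{j\neq i}$. Since $J_i$ is determined by $(y,m)$, the claim follows.

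Let $Z^+$ be the system $(y,m,\rho)$. Each round reveals, for each $i$, which cell of a known finite partition contains $w_i$. So after each round the $w_i$ are still conditionally independent and uniform on known sets. Therefore Lemma \ref{L:indep} applies to each round. Let $J_e^+$ be the final set for $w_e$. The entropies of the rounds telescope, and we get
\[Z^+\cong_YY\times B_{H^+},\qquad H^+=-\E[1_S(e)\log|J_e^+|].\]
Here $|J_e^+|$ is the probability of the observed value of $(m_e,\rho_e)$, given $y$ and $(w_j)_{j<e}$. As $\E(\rho_e\mid y)\leq2$, we have $H^+\leq\delta(S)(\log|L|+\log4)$.

By the claim, we can run the same argument over $Z$, starting from the sets $J_i$ in place of the cubes. The final sets are the same, so $Z^+\cong_ZZ\times B_{H^+-H}$. Take the product of both descriptions with $B_{t-H^+}$.
\end{proof}

\begin{cor}\label{C:causal}
Let $p_i(\cdot\mid m)$, $i\in S$, be probability vectors on $L$ over $Y$ which depend only on $(m_j)_{j<i}$. Suppose that
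\[\|p_i(\cdot\mid m)-p_i(\cdot\mid m')\|_1\leq\sum_{j:\,m_j\ne m_j'}\gamma_{ij},\qquad\sum_j\gamma_{ij}\leq\frac1{2|L|}.\]
For almost every $y$ there is exactly one law on $L^S$ under which $m_i$ has distribution $p_i(\cdot\mid m)$ given $(m_j)_{j<i}$, for all $i$. The conclusion of Lemma \ref{L:causal} holds for this extension, with $H=\E[1_S(e)H(p_e(\cdot\mid m))]$.
\end{cor}

\begin{proof}
Cut $[0,1)$ into consecutive intervals of lengths $p_i(a\mid m)$, $a\in L$, and let $F_i(w,m)$ name the interval containing $w$. This is a causal rule, and its solution has the required law. Conversely, given $m$ with such a law, choose each $w_i$ independently and uniformly in the interval named by $m_i$. Then $w_i$ is uniform on $[0,1)$ given $(m_j,w_j)_{j<i}$. So the $w_i$ are independent and uniform, and $m$ is the unique solution.
\end{proof}

\section{Deforming an Algebraic Action}\label{S:deform}

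\subsection{Changing a sparse set of equations}

\begin{lem}\label{L:hop}
For all $k$ and $C$ there are $\eps,C_1>0$ with the following property. Let $M,M'$ be integral matrices over a system $Y$ with $\|M^{\pm1}\|,\|M'^{\pm1}\|\leq C$. Let $(Q_i)_{i\in S}$ be disjoint subsets of $I$ over $Y$, each of size at most $k$. Suppose that $M$ and $M'$ agree outside the rows $Q=\bigcup_iQ_i$. Write $P=(M'M^{-1})_{QQ}=D+R$, where $D$ is the block diagonal part, and suppose $\|R\|\leq\eps$. Then
\[X_M\times B_t\cong_YX_{M'}\times B_{t+\Ld(M)-\Ld(M')}\qquad\text{for all }t\geq C_1\delta(S).\]
\end{lem}

\begin{proof}
Implied constants depend only on $k$ and $C$. By \eqref{E:corner}, $\|P^{\pm1}\|\leq C^2$, so $\|D^{\pm1}\|=O(1)$ for small $\eps$. Order the blocks by their labels $i$. Taking the strictly upper triangular part $[\,\cdot\,]_+$ does not increase norms. So the equation $N=-[D^{-1}R(1+N)]_+$ has a solution of norm $O(\eps)$, by contraction. Put $U_+=1+N$. Then $PU_+$ is lower triangular. Let $\Delta$ be its block diagonal part, and put $U_-=PU_+\Delta^{-1}$. We obtain
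\[P=U_-\Delta U_+^{-1},\qquad\|U_\pm-1\|=O(\eps),\qquad\|\Delta^{\pm1}\|=O(1),\]
with $U_+-1$ strictly upper and $U_--1$ strictly lower triangular. The power series for $\Ld$ gives $\Ld(U_\pm)=0$. Hence
\begin{equation}\label{E:delta}
\E[1_S(e)\log|\det\Delta_e|]=\Ld(P)=\Ld(M')-\Ld(M).
\end{equation}

Let $Z$ be the extension of $Y$ with fiber $\{z\in\T^I:Mz=0\text{ off }Q\}$ and Haar measure. For $x\in X_M$, $x'\in X_{M'}$ and $w,w'\in[0,1)^Q$, define
\[\Phi(x,w)=x+M^{-1}U_+w,\qquad\Phi'(x',w')=x'+M'^{-1}U_-w'.\]
If $w$ is uniform, then $U_+w$ is Haar distributed modulo $1$. Indeed, among finitely many blocks, the least one contains a uniform summand which does not occur in the others, and we can induct. Since $X_M$ is the kernel of $M\colon Z\to\T^Q$, the map $\Phi$ is measure-preserving onto $Z$. The same holds for $\Phi'$.

Fix $(x,w)$ and put $v=\{M'x\}|_Q$. The solutions $(x',w')$ of $\Phi'(x',w')=\Phi(x,w)$ correspond to the integer vectors $m$ with $U_-w'=v+U_-\Delta w-m$ for some $w'\in[0,1)^Q$. Such an $m$ is bounded by a constant. The condition $w'\in[0,1)^Q$ reads
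\[m_i=\big\lfloor\Delta_iw_i+(U_-^{-1}v)_i-((U_-^{-1}-1)m)_i\big\rfloor .\]
Take for $L$ a large fixed box of integer vectors. For small $\eps$ this is a causal rule over $X_M$. To check (b), note that changing $m$ on a set of blocks moves the argument of the floor by at most a constant times the corresponding entries of $U_-^{-1}-1$. Also, a coordinate of $\Delta_iw_i$ lies within $\gamma$ of a given coset of $\Z$ with probability $O(\gamma)$.

By Lemma \ref{L:causal}, almost every $z$ has exactly one preimage under $\Phi'$. The symmetric argument, with $P^{-1}=U_+\Delta^{-1}U_-^{-1}$ and the reversed order, gives labels $m'$ and shows the same for $\Phi$. Thus $\Phi$ and $\Phi'$ are isomorphisms.

Put $\xi=w'-\Delta w=U_-^{-1}(v-m)$. Since $M^{-1}U_+=M'^{-1}U_-\Delta$ on vectors supported in $Q$, we have $x-x'=M'^{-1}U_-\xi$. So $(y,x,m)$, $(y,x,\xi)$, $(y,x',\xi)$ and, by symmetry, $(y,x',m')$ all generate the same factor $E$ of $Z$. The cells of Lemma \ref{L:causal} for the two rules are
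\[J_i=\{w\in[0,1)^{Q_i}:\Delta_iw+\xi_i\in[0,1)^{Q_i}\},\qquad J_i'=\Delta_iJ_i+\xi_i.\]
By \eqref{E:delta}, their entropies satisfy $H'-H=\Ld(M)-\Ld(M')$, which is $O(\delta(S))$. For $t\geq C_1\delta(S)$, Lemma \ref{L:causal} gives
\[X_M\times B_t\cong_YE\times B_{t-H}\cong_YX_{M'}\times B_{t-H+H'}.\qedhere\]
\end{proof}

\subsection{Rewiring the tree}

A matrix over $Y$ is \emph{local} if it has finitely many distinct entries and its nonzero entries join sites at bounded distance. The least such bound is its \emph{range}.

\begin{thm}\label{T:rewire}
Let $M$ be a local integral matrix over a system $Y$, and suppose that $M^{-1}$ is a norm limit of local matrices. Then
\[X_M\times B_t\cong_YY\times B_{\Ld(M)+t}\qquad\text{for every }t>0.\]
\end{thm}

\begin{proof}
A \emph{wiring} is a family $\alpha=(\alpha_s)_{s\in\Sigma}$ of permutations of $G$ over $Y$. Since $G$ is free, it defines a right action $i\cdot g$ with $i\cdot s=\alpha_s(i)$. The standard wiring has $i\cdot g=ig$. For a local matrix $P$, viewed as a matrix of $n\times n$ blocks, define
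\[(P^\alpha x)_i=\sum_gP(i,ig)\,x_{i\cdot g}.\]

\emph{Step 1: wirings which preserve the local picture.} Fix a finite, adjoint-closed family of local matrices, and let $R$ be at least twice their ranges. Choose a finite coloring $c_0$ of $G$ over $Y$ which distinguishes sites at distance at most $R$. We also require that $c_0(i)$ determines $P(i,ig)$ for every $g$ and every $P$ in the family. Put
\[c(i)=(c_0(ig))_{|g|\leq R},\qquad D_{s,a,a'}=\{i:c(i)=a,\ c(is)=a'\}.\]
Call $\alpha$ \emph{compatible} if $\alpha_s$ maps each $D_{s,a,a'}$ onto $D_{s,a,a'}s$. Then $c(i\cdot s)=c(is)$ for $s\in\Sigma^{\pm1}$. Induction on $|g|$ gives $c_0(i\cdot g)=c_0(ig)$ for $|g|\leq R$. In particular $i\cdot g\neq i$ for $0<|g|\leq R$. It follows that, for $P,P'$ in the family,
\[(PP')^\alpha=P^\alpha P'^\alpha,\qquad(P^*)^\alpha=(P^\alpha)^*,\qquad\tau(P^\alpha)=\tau(P),\qquad\|P^\alpha\|\leq\|P\|.\]

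Choose a local $P$ with $\|1-PM\|,\|1-MP\|\leq1/2$, and put $M$, $P$, $1-PM$ and $1-MP$ in the family. For every compatible $\alpha$, the matrix $M^\alpha$ is then integral, with
\begin{equation}\label{E:neumann}
(M^\alpha)^{-1}=\sum_{k\geq0}(1-P^\alpha M^\alpha)^kP^\alpha,\qquad\|(M^\alpha)^{-1}\|\leq2\|P\|.
\end{equation}
So the spectrum of $(M^\alpha)^*M^\alpha$ lies in a compact subset of $(0,\infty)$ depending only on $M$ and $P$. Approximate $\log$ on this set by a polynomial, and add enough powers of $M^*M$ to the family. We may then assume
\begin{equation}\label{E:flat}
|\Ld(M^\alpha)-\Ld(M)|\leq t/2\qquad\text{for all compatible }\alpha.
\end{equation}

\emph{Step 2: a compatible wiring with finite orbits.} The \emph{type} of $i$ is $(c(i),(c(is))_{s\in\Sigma^{\pm1}})$. Each set $D_{s,a,a'}$ or $D_{s,a,a'}s$ is a union of types. So the equalities $\delta(D_{s,a,a'})=\delta(D_{s,a,a'}s)$ are homogeneous linear equations, with integer coefficients, in the densities of the types. Hence the vector of densities is a finite sum $\sum_j\lambda_j\pi_j$, where $\lambda_j>0$ and each $\pi_j$ is a nonnegative integer solution.

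Let $F_j$ be a finite set with $\pi_j(\vartheta)$ points of each type $\vartheta$. The equations provide permutations of $F_j$, one for each $s$, which satisfy the compatibility condition. Partition $G$, over $Y$, into sets indexed by the points of the $F_j$. A point of $F_j$ receives a set of its own type and of density $\lambda_j$. By ergodicity, sets of equal density are in bijection over $Y$. Use such bijections to identify the sets belonging to one $F_j$, and transport the permutations. This gives a compatible wiring $\beta$ with orbits of bounded size.

The matrix $M^\beta$ is block diagonal. The fiber of $X_{M^\beta}$ is thus a product of finite groups, whose orders are the absolute determinants of the blocks. By Lemma \ref{L:indep},
\begin{equation}\label{E:end}
X_{M^\beta}\cong_YY\times B_{\Ld(M^\beta)}.
\end{equation}

\emph{Step 3: the path.} We show that the isomorphism class over $Y$ of
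\[Z_\alpha=X_{M^\alpha}\times B_{t+\Ld(M)-\Ld(M^\alpha)}\]
is the same for all compatible $\alpha$. By \eqref{E:end}, this proves the theorem.

Permutations of $G$ over $Y$ are the elements of the full group of $Y$. The full group of an ergodic probability measure-preserving equivalence relation on a nonatomic space is simple \cite[Section 4]{Kechris}, so it is generated by involutions. Apply this to the restriction to each $D_{s,a,a'}$. It is then enough to compare $\alpha$ with the wiring $\alpha'$ obtained by replacing one $\alpha_s$ by $\alpha_s\iota$, where $\iota$ is an involution preserving each $D_{s,a,a'}$.

Performing only some of the transpositions of $\iota$ gives a compatible wiring, which we call a \emph{hybrid}. Let $\mathcal G$ be the graph formed by the edges of $\alpha$, $\alpha'$ and $\iota$. It has bounded degree and contains the edges of every hybrid. A transposition affects only rows within a fixed $\mathcal G$-distance of it. These rows form a block of size at most some $k$. Let $\eps,C_1$ be given by Lemma \ref{L:hop} for this $k$ and $C=\max(\|M\|,2\|P\|)$.

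By \eqref{E:neumann} there is an $R_1$ such that, for all hybrids $\gamma,\gamma'$, the matrix $M^{\gamma'}(M^\gamma)^{-1}$ is within $\eps$ of a matrix of $\mathcal G$-range at most $R_1$. Label each transposition by its smaller site. Color the transpositions so that blocks of the same color are at $\mathcal G$-distance greater than $R_1$, and each color has density at most $t/(2C_1)$. Now perform the transpositions one color at a time. By \eqref{E:flat}, the Bernoulli factor always has entropy at least $t/2$. So Lemma \ref{L:hop} applies at each of these finitely many steps, and $Z_\alpha\cong_YZ_{\alpha'}$.
\end{proof}

\section{Splitting Off a Bernoulli Factor}\label{S:split}

From now on $X=X_f$ and $h=\log\det f$. Theorem \ref{T:rewire} has the following consequence, since base entropy is an isomorphism invariant:
\begin{equation}\label{E:whichh}
\text{if }X\times B_t\cong B_{t'},\text{ then }t'=h+t.
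\end{equation}

Suppose first that $2f^{-1}$ has integer coefficients. The map $v\mapsto2vf^{-1}$ modulo $2$ then embeds $\Z(G)^{\oplus n}/\Z(G)^{\oplus n}f$ in a free $\mathbb F_2(G)$-module. Submodules of free modules over this ring are free \cite{Lewin}. So $X$ is a full shift, and Theorem \ref{T:main} follows from \eqref{E:whichh}.

We exclude this case in what follows. Then $X\neq0$, and so $h>0$ by \cite[Corollary 1.5]{Hayes} and \cite{HayesFK}. Moreover, some column $(e,l)$ of $A^{-1}$ has an entry outside $\frac12\Z$. The numbers $(aA^{-1})_{(e,l)}$, with $a$ a finitely supported integer row vector, form a group containing this entry and $\Z$. We can therefore fix such an $a$ with
\[\kappa=2(aA^{-1})_{(e,l)}\in(0,1).\]

\subsection{A determinantal process}

In this section we identify a site $i$ with the index $(i,l)$. Let $A_i$ be the corresponding row of $A$, and let $a_i$ be the translate of $a$ by $i$. For $T\subseteq G$ and $b\in\{0,1\}^T$, form $A_b$ from $A$ by replacing, for each $i\in T$,
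\[A_i\quad\text{by}\quad2a_i\ \text{ if }b_i=1,\qquad\qquad A_i\quad\text{by}\quad A_i-2a_i\ \text{ if }b_i=0.\]
Define $\bar A_b$ in the same way, but with $a_i$ in place of $2a_i$ when $b_i=1$.

Put $\Pi_{ij}=(2a_iA^{-1})_j$ for $i,j\in T$, and write $\Pi=\kappa+R$. We fix $R_0$ so large that $\|R\|$ is as small as the arguments below require, in terms of $\kappa$, whenever $T$ is $R_0$-separated. All sets $T$ will be $R_0$-separated.

The matrix $(A_bA^{-1})_{TT}$ has its rows taken from $\Pi$ and $1-\Pi$. It is thus a small perturbation of a diagonal matrix with entries $\kappa$ and $1-\kappa$. The Neumann series gives the following facts.
\begin{enumerate}[({N}1)]
\item $A_b$ and $\bar A_b$ are invertible, and the entries of their inverses are continuous functions of $(T,b)$.
\item These inverses are dominated entrywise by a nonnegative matrix $\Gamma_T$ which does not depend on $b$. Its norm is bounded uniformly in $T$. Its row and column sums over distances greater than $r$ tend to $0$ as $r\to\infty$, uniformly in $T$.
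\item Either inverse takes a bounded vector $v$ to $A^{-1}(v+v')$, where $v'$ is supported on $T$ and $\|v'\|_\infty=O(\|v\|_\infty)$.
\end{enumerate}

Define a law $\nu_T$ on $\{0,1\}^T$ by
\[\nu_T(b|_F=\beta)=\det(A_\beta A^{-1})_{FF}\qquad(F\subseteq T\text{ finite},\ \beta\in\{0,1\}^F).\]
These numbers are positive by diagonal dominance, and consistent by multilinearity. Note that $\nu_T(b_i=1)=\kappa$, and that the marginal on $T_0\subseteq T$ is $\nu_{T_0}$.

Let $T=T_0\sqcup T'$ and $b_0=b|_{T_0}$. Put $\Pi^{b_0}_{ij}=(2a_iA_{b_0}^{-1})_j$ for $i,j\in T'$. Eliminating the coordinates in $T_0$ gives
\begin{equation}\label{E:schur}
\Pi^{b_0}=\Pi_{T'T'}-R_{T'T_0}\big(\operatorname{diag}(\kappa-1+b_0)+R_{T_0T_0}\big)^{-1}R_{T_0T'}.
\end{equation}
So $\Pi^{b_0}$ is close to $\kappa$, and in particular $\|2\Pi^{b_0}-1\|<1$. For finite $F\subseteq T'$,
\begin{equation}\label{E:cond}
\nu_T(b|_F=\beta\mid b_0)=\det(A_{b_0\cup\beta}A_{b_0}^{-1})_{FF}.
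\end{equation}
For finite $T_0$ this is multiplicativity of the determinant. The general case follows from (N1) and martingale convergence.

Take $T_0=\{j\in T:j<i\}$. The conditional probability that $b_i=1$ is then $\Pi^{b_0}_{ii}$. Expand \eqref{E:schur} as a sum over paths from $i$ to $i$. Changing $b$ on a set affects only the paths which meet that set. So the coefficients $\gamma_{ij}$ of Corollary \ref{C:causal} can be chosen with
\[\sum_j\gamma_{ij}\leq4\sum_{k\geq1}k\|R\|^{k+1}\min(\kappa,1-\kappa)^{-k}\leq1/4.\]
Thus Corollary \ref{C:causal} applies to $\nu_T$.

\subsection{The splitting}

Fix a number $u\in(0,1)$, to be specified shortly. Let $\epsilon_b$ be the vector equal to $2b_i-1$ at $i\in T$ and to $0$ elsewhere. For $T$ over a system $Y$, let $W_T$ be the system of triples $(y,b,z)$, where $b$ has law $\nu_T$ and $z$ is Haar distributed on the coset
\[uA_b^{-1}\epsilon_b+X_{\bar A_b}.\]
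Thus $W_\varnothing=Y\times X$, and $W_T\cong X_{\bar A_b}$ over the system $(y,b)$.

Let $T=T_0\sqcup T'$ over $Y$. Adjoin to $W_T$ independent fair bits $c_i\in\{0,1\}$ at the sites $i\in T'$ with $b_i=1$, and put $c=0$ elsewhere. Define
\begin{equation}\label{E:merge}
z_1=z+A_b^{-1}c,\qquad w=\{Az_1\}|_{T'},\qquad z_0=z_1-A_{b_0}^{-1}w.
\end{equation}
Modulo $1$, $w_i$ is the sum of $u(AA_b^{-1}\epsilon_b)_i$ and a variable whose joint law with $b$ does not depend on $u$. The coefficient of $u$ is close to $1/\kappa$ or to $-1/(1-\kappa)$, so it is nonzero. By Fubini's theorem, for almost every $u$,
\begin{equation}\label{E:generic}
w_i\neq0\quad\text{almost surely, for all }i\in T'.
\end{equation}
The pairs $(T_0,T)$ used in this paper have only countably many laws. They depend on two rational parameters $q,q'$ and not on $u$. We fix a $u$ for which \eqref{E:generic} holds for all of them.

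\begin{lem}\label{L:split}
The map $(y,b,z,c)\mapsto(y,b_0,z_0)$ is an isomorphism onto $W_{T_0}$. Consequently
\[W_{T_0}\cong W_T\times B_{\eta(T')}\quad\text{over }(y,b_0),\qquad\text{where }\eta(T')=\kappa\,\delta(T')\log2 .\]
\end{lem}

\begin{proof}
Fix $y$ and $b_0$. Let $Z\subseteq\T^I$ be the coset defined by the equations of the fiber of $W_{T_0}$ in the rows outside $T'$. That fiber is $\Xi=\{z\in Z:A_iz=0\text{ for }i\in T'\}$. For $\beta\in\{0,1\}^{T'}$, let $\Xi_\beta\subseteq Z$ be defined by
\[2a_iz=u\ \text{ if }\beta_i=1,\qquad(A_i-2a_i)z=-u\ \text{ if }\beta_i=0.\]
The map $(z,c)\mapsto z_1$ is a measure-preserving bijection onto $\Xi_{b|T'}$. It remains to study $z_1\mapsto z_0$.

\emph{Bijectivity.} Given $z_0\in\Xi$, we look for $w\in[0,1]^{T'}$ such that $z_1=z_0+A_{b_0}^{-1}w$ lies in some $\Xi_\beta$. Put $v_i=\{2a_iz_0-u\}$ and $\sigma=2v+(2\Pi^{b_0}-1)w$. Modulo $1$,
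\[2a_iz_1-u=\frac{w_i+\sigma_i}2,\qquad(A_i-2a_i)z_1+u=\frac{w_i-\sigma_i}2.\]
One of these vanishes if and only if $w_i=\operatorname{dist}(\sigma_i,2\Z)$. Since $\|2\Pi^{b_0}-1\|<1$, this system has exactly one solution $w$, by contraction in the supremum norm. Both expressions vanish exactly when $w_i\in\{0,1\}$. Adopt the convention that $w_i\in[0,1)$ when $\beta_i=1$, and $w_i\in(0,1]$ when $\beta_i=0$. We then have a Borel bijection $\bigsqcup_\beta\Xi_\beta\to\Xi$. By \eqref{E:generic} it agrees almost everywhere with \eqref{E:merge}.

\emph{The measure.} First let $T'$ be finite. The group $\R^{T'}$ acts on $Z$ by the translations $A_{b_0}^{-1}w$, and $\Xi$ and the $\Xi_\beta$ are cross-sections. The map $(z,w)\mapsto z+A_{b_0\cup\beta}^{-1}w$ is a measure-preserving bijection $\Xi_\beta\times[0,1)^{T'}\to Z$. So the transverse measure on $\Xi_\beta$ is Haar measure multiplied by the determinant in \eqref{E:cond}. In the same way, the transverse measure on $\Xi$ is Haar measure. A bijection between cross-sections which moves points along orbits preserves transverse measures. This proves the finite case.

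In general, exhaust $T'$ by finite sets $F$, and use the same $b$ for all of them. Realize $z_1$ and its analogues $z_1^F$ by applying the appropriate retractions $r_M$ to a single Haar distributed $\zeta\in\T^I$, and then translating to the appropriate cosets. By (N1) and (N2), $z_1^F\to z_1$ coordinatewise. By \eqref{E:generic}, $w^F\to w$ almost surely, and hence $z_0^F\to z_0$. Each $z_0^F$ is Haar distributed on $\Xi$, so $z_0$ is too.

The last assertion follows from Lemma \ref{L:indep}, applied to the bits $c$.
\end{proof}

\subsection{Isomorphisms with a key}

Let $K=(\Z/2\Z)^G$ with the uniform product measure. Fix a factor map from $K$ onto two independent families of independent uniform variables indexed by $G$. For rational $q$, use the first family to open each site with probability $q$. Let $S_q$ be the set of open sites having no other open site within distance $R_0$. We only use $q>0$ so small that the probability of an open site within distance $R_0$ of $e$ is at most $1/3$.

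\begin{defn}\label{D:adm}
An isomorphism $\Theta\colon K\times X\to K\times B_h$ over $K$ is \emph{admissible} if, for some $S=S_q$ and $0<t<\eta=\eta(S)$, it is obtained by applying in turn:
\begin{enumerate}[(a)]
\item the isomorphism $K\times X\to W_S\times B_{\eta-t}\times B_t$ given by Lemma \ref{L:split} and some identification, over $(K,b)$, of the bits $c$ with $B_{\eta-t}\times B_t$;
\item some isomorphism $\Psi\colon W_S\times B_{\eta-t}\to K\times B_{h-t}$ over $K$;
\item some isomorphism $B_{h-t}\times B_t\to B_h$.
\end{enumerate}
\end{defn}

The factor $B_t$ is a reserve which $\Psi$ does not touch.

\begin{prop}\label{P:adm}
Admissible isomorphisms exist.
\end{prop}

\begin{proof}
Take $t=\eta/2$, and let $K_b$ be the system $(K,b)$. By (N2), Theorem \ref{T:rewire} applies to $\bar A_b$ over $K_b$. So $W_S\times B_t\cong_{K}K_b\times B_{\Ld(\bar A_b)+t}$. By \eqref{E:corner}, $\Ld(\bar A_b)=h+O(q)$. As $h>0$, this exceeds $\delta(S)\log8$ when $q$ is small. Corollary \ref{C:causal} then gives $W_S\times B_t\cong_KK\times B_{h'}$ for some $h'$. Finally $h'=h-t$, by \eqref{E:whichh}.
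\end{proof}

\section{Reading a Key from a Rare Pattern}\label{S:marker}

In this section $N\to\infty$, and implied constants depend only on $f$ and the choices already made.

\subsection{The pattern}

Choose $l'$ so that the projection of $X$ to the coordinate $(e,l')$ is a nontrivial subgroup $\mathbb H\subseteq\T$. Write $x[i]=x_{(i,l')}$. Choose disjoint closed arcs $J_0,J_1$ with the same $\mathbb H$-Haar measure $\theta\in(0,1/2]$, whose endpoints are not atoms.

Put $\eps=N^{-2}$. A Neumann series about a finitely supported approximate inverse shows that the tails of $f^{-1}$ decay exponentially. So there is an $R=O(\log N)$ such that the row sums of $|A^{-1}|$ over distances greater than $R$ are at most $\eps$. Let $D=2(R+R_A)$, where $R_A$ is the range of $A$. A ball of radius $D$ has $N^{O(1)}$ points.

Write a Haar distributed $x\in X$ as $r_A(\zeta)$. Then $x[i]$ is within $\eps$ of a function of the coordinates of $\zeta$ within distance $D/2$ of $i$. Suppose we have a $D$-separated set of $k\leq2N$ sites. Assign to each site an arc obtained from an $\mathbb H$-translate of $J_0$ or $J_1$ by moving its endpoints by $O(\eps)$. Comparison with independent variables gives
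\begin{equation}\label{E:arcs}
\PP(\text{each }x[i]\text{ lies in its arc})=(\theta+O(\eps))^k=(1+o(1))\theta^k.
\end{equation}

Our window is
\[F=\{g_k:1\leq k\leq N\},\qquad g_k=s_1^{2^k}s_2s_1^{D+1}.\]
Suppose $jg_k=g_{k'}g$ with $|g|\leq D$. If $g=e$, then $j=s_1^{2^{k'}-2^k}$. Otherwise the reduced word of $j$ begins with $s_1^{2^{k'}}s_2$ and ends with $s_2^{-1}s_1^{-2^k}$. So $F$ is $D$-separated, and each $j\neq e$ admits at most one such pair $(k,k')$. In particular,
\begin{equation}\label{E:sidon}
F\cup jF\text{ contains a }D\text{-separated set of size }2N-1\qquad(j\neq e).
\end{equation}

Define $\phi\colon X\to\{*,0,1\}^G$ as follows. Put $\phi(x)_i=\sigma\in\{0,1\}$ if $x[ig]\in J_\sigma$ for all $g\in F$, and $\phi(x)_i=*$ otherwise. By \eqref{E:arcs}, each of the values $0,1$ has probability $(1+o(1))\theta^N$.

Let $\lambda=(\theta+C\eps)^N$, for a constant $C$ fixed in the next proof. Let $V$ be the Bernoulli shift on $\{*,0,1\}^G$ with base weights proportional to $(1,\lambda,\lambda)$. Its base entropy is $O(N2^{-N})$.

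\subsection{Exchanging the pattern with a Bernoulli shift}

Let $K'$ be a copy of $K$. Let $S'=S_{q'}$ over $K'$, where $q'=2^{-\lceil N/2\rceil}$. For a point $(k',b,z)$ of $W_{S'}$ with bits $c$, let $x\in X$ be the point given by Lemma \ref{L:split}. It is Haar distributed and independent of $k'$. By (N3), $z-x$ is the image under $A^{-1}$ of a bounded vector supported on $S'$.

\begin{lem}\label{L:marker}
For each $N$ choose any $t>0$. For large $N$ there is an automorphism of $W_{S'}\times V\times B_t$ over $(k',b)$, taking $(z,v)$ to $(\hat z,\hat v)$, such that:
\begin{enumerate}[(i)]
\item each coordinate of $\hat z-z$ tends to $0$ in probability;
\item $\PP(\hat v_e\neq\phi(x)_e)=o(\theta^N)$.
\end{enumerate}
In (ii), the bits $c$ may be coupled in any way with the coordinates in $V\times B_t$.
\end{lem}

\begin{proof}
Call $i$ \emph{clear} if $d(iF,S')>R$. A site is clear with probability $1-o(1)$. On the window $iF$ of a clear site, $z$ is within $O(\eps)$ of $x$. So \eqref{E:arcs} holds for $z$ on clear windows, conditionally on $k'$.

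Let $\chi_\sigma\colon\T\to[0,1]$ be $\eps^{-1}$-Lipschitz, equal to $1$ on $J_\sigma$, and zero outside the $\eps$-neighborhood of $J_\sigma$. Put $\psi_{i,\sigma}(z)=\prod_{g\in F}\chi_\sigma(z[ig])$. For large $N$, $\psi_{i,0}+\psi_{i,1}\leq1$.

\emph{Step 1: a move at one site.} For Haar distributed $\zeta$, restrict the bounded integer vector $A\{\zeta\}-\{A\zeta\}$ to the sites within distance $R$ of $iF$. Let $\pi_i$ be the law of the resulting vector $m$. On $iF$, the point $A^{-1}m$ is within $O(\eps)$ of the Haar distributed point $r_A(\zeta)$.

Put $\xi_m=\bar A_b^{-1}m\in X_{\bar A_b}$. Translation by $\xi_m$ preserves the fiber of $W_{S'}$. By (N3), on every clear window $\xi_m$ is within $O(\eps)$ of $A^{-1}m\in X$. Likewise, every point $z$ of the fiber is within $O(\eps)$ of a point of $X$ there. By \eqref{E:arcs} we can choose $C$ so that, for clear $i$ and all such $z$,
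\[\sum_m\pi_i(m)\psi_{i,\sigma}(z-\xi_m)\leq\lambda.\]

A \emph{move} at a clear site $i$ chooses a label and changes the pair $(z,v_i)$ as follows:
\begin{align*}
(z,*)&\to(z+\xi_m,\sigma)&&\text{with label }(\sigma,m)\text{ and probability }\pi_i(m)\psi_{i,\sigma}(z),\\
(z,\sigma)&\to(z-\xi_m,*)&&\text{with label }(\sigma,m)\text{ and probability }\lambda^{-1}\pi_i(m)\psi_{i,\sigma}(z-\xi_m).
\end{align*}
With the remaining probability the label is ``stay'' and nothing changes. The weights $(1,\lambda,\lambda)$ give detailed balance. That is, if the old state has the law of $W_{S'}\times V$, then the law of (old state, label, new state) is symmetric.

\emph{Step 2: moves at all sites.} Let $L$ be the finite set of labels, translated to $e$. Color the clear sites, over $K'$, so that each class has density at most $t/\log(4|L|)$ and is very widely separated. Consider one class $S$. Given $(z,v)$ and labels on $S$, let $z^{(i)}$ be $z$ plus the displacements $\pm\xi_m$ at the sites $j<i$ of $S$. This sum converges by (N2). Let $p_i$ be the law of the label of a move at $i$ from $(z^{(i)},v_i)$. It is a Lipschitz function of $z^{(i)}$ on $iF$. So by (N2), Corollary \ref{C:causal} applies once the separation is large enough. Let $E$ be the resulting extension of $W_{S'}\times V$. Performing all the moves defines a final state.

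We claim that the final state has the law of $W_{S'}\times V$, and that given the final state the labels follow the same rule in the reversed order. We also claim that the states just before and just after the move at any site have this law. Fix $(k',b)$. If only finitely many sites of $S$ may move, the claims follow from detailed balance. Let these finite sets increase to $S$, and take a weak limit of the laws of $(z,v,\text{labels})$. All states and transition probabilities are continuous functions of these variables. So the limit satisfies the claims, and it has the forward conditional probabilities $p_i$. By the uniqueness in Corollary \ref{C:causal}, it is the law of $E$.

The initial and final states determine each other given the labels. The forward and backward rules have the same entropy $H$, since both are evaluated at a stationary state. Corollary \ref{C:causal} now gives
\[W_{S'}\times V\times B_t\cong E\times B_{t-H}\cong W_{S'}\times V\times B_t,\]
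where the left side carries the initial state and the right side the final state. Compose these automorphisms over all colors.

\emph{Step 3: estimates.} The expected change of a continuous function of $z$ is at most the sum, over sites $j$, of the expected change caused by one move at $j$ from a stationary state. This is the triangle inequality for finitely many moves, and it passes to the limit above. Given $k'$, a move at $j$ changes the state with probability $O(\theta^N)$. Each index is within distance $R$ of at most $N^{O(1)}$ windows. So by (N2), each coordinate of $z$ moves by at most $N^{O(1)}\theta^N$ on average. This proves (i).

For (ii), condition on a $k'$ for which $e$ is clear. Fix $\sigma$ and put $\psi=\psi_{e,\sigma}$. Let $z'$ be the state just before the move at $e$. By detailed balance, a move at a clear $j\neq e$ changes $\psi$ on average by at most
\[2\sum_{\sigma',m}\pi_j(m)\,\E\big[\psi_{j,\sigma'}(z)\,|\psi(z+\xi_m)-\psi(z)|\big].\]
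For fixed $m$, the integrand vanishes outside an event of probability $O(\theta^{2N})$, by \eqref{E:arcs} and \eqref{E:sidon}. It is bounded by a constant times $\eps^{-1}$ times the sum of the entries of $\Gamma_{S'}$ from $F$ to the $R$-neighborhood of $jF$. Summing over $j$ gives
\[\E|\psi(z')-\psi(z)|\leq N^{O(1)}\theta^{2N}=o(\theta^N).\]
Comparing slightly smaller and slightly larger arcs in \eqref{E:arcs} gives
\[\E|\psi(z)-1_{\{\phi(x)_e=\sigma\}}|=o(\theta^N),\qquad\E[\psi(z')(1-\psi(z'))]=o(\theta^N).\]
If $v_e=*$, the move at $e$ produces $\hat v_e=\sigma$ with probability $\psi(z')$. Also $v_e$ is independent of $z'$, and $\PP(v_e\neq*)=o(1)$. Hence $\E[\psi(z')1_{\{\hat v_e\neq\sigma\}}]=o(\theta^N)$, and so
\[\PP(\phi(x)_e=\sigma,\ \hat v_e\neq\sigma)=o(\theta^N).\]
This remains true without the conditioning, because $x$ is independent of $k'$ and $e$ is clear with probability $1-o(1)$. Finally, $\PP(\phi(x)_e=\sigma)$ and $\PP(\hat v_e=\sigma)$ are both $(1+o(1))\theta^N$. This proves (ii).
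\end{proof}

\subsection{Generating the key}

The next lemma is a variant of the example of Ornstein and Weiss \cite{OW}. The point is that each bit of the key depends on few nontrivial labels of $V$.

\begin{lem}\label{L:key}
For each $N$, let $V'$ be any nontrivial Bernoulli shift. There are a factor map $\mathbf k\colon V\times V'\to K$ and a Borel equivariant map $\hat{\mathbf k}\colon X\to K$ such that $\PP(\mathbf k(\hat v,v')_e\neq\hat{\mathbf k}(x)_e)\to0$.
\end{lem}

\begin{proof}
Let $O_r$ be the sphere of radius $r$ about $e$. By Lemma \ref{L:marker}(ii), we can choose $r=r(N)$ with
\[\lambda|O_r|\to\infty,\qquad|O_r|\,\PP(\hat v_e\neq\phi(x)_e)\to0.\]
Call $i$ \emph{good} for $v$ if, for every $s\in\Sigma^{\pm1}$, there is a $g\in O_r$ beginning with $s$ such that $v_{ig}\neq*$. At a good site, let $\mathbf k_i$ be the sum modulo $2$ of the labels $v_{ig}\neq*$, $g\in O_r$. At the other sites, use the output of a fixed factor map $V'\to K$.

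Condition on the set $\{i:v_i\neq*\}$. The labels on it are independent fair bits, and the good sites are known. In a finite set of good sites, take a site $i$ with $|i|$ maximal. Its sum includes a label at a site of length $|i|+r$ lying beyond $i$ in the tree. No other site of the finite set is at distance $r$ from that site. By induction, the values at good sites are independent fair bits. So $\mathbf k$ is a factor map onto $K$.

Let $\hat{\mathbf k}(x)_i$ be the same sum computed from $\phi(x)$. With probability tending to $1$, the site $e$ is good for $\hat v$ and $\hat v=\phi(x)$ on $O_r$.
\end{proof}

\section{Proof of the Main Theorem}\label{S:proof}

Realize $B_h$ over a finite alphabet. For an admissible $\Theta$, let $\mu_\Theta$ be the joint law of $x\in X$ and the output $\omega\in B_h$. This is a joining of $X$ and $B_h$.

\subsection{Making the key irrelevant}

\begin{prop}\label{P:step}
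Let $\Theta$ be admissible. There are admissible isomorphisms $\Theta_N$ such that $\mu_{\Theta_N}\to\mu_\Theta$ weakly and
\[\operatorname{dist}_{L^2(\mu_{\Theta_N})}(\varphi,L^2(X))\to0,\qquad\operatorname{dist}_{L^2(\mu_{\Theta_N})}(\varphi',L^2(B_h))\to0\]
for all $\varphi\in C(B_h)$ and $\varphi'\in C(X)$.
\end{prop}

\begin{proof}
Let $q,\eta,t,\Psi$ be the data of $\Theta$. The key of $\Theta_N$ will be $K'$. Let $S'$ be as in Section \ref{S:marker}, and put $\eta'=\eta(S')$. Since $\eta'\asymp2^{-N/2}$, for large $N$ we can write
\[B_{\eta'}=C'\times B_{\eta'/4},\qquad C'=V\times V'\times B_{\eta'/4},\]
with $V'$ a nontrivial Bernoulli shift. We construct $\Theta_N$ in five steps.

\emph{Step 1.} Split $K'\times X\cong W_{S'}\times C'\times B_{\eta'/4}$ by Lemma \ref{L:split}. Set the last factor aside as the reserve of $\Theta_N$.

\emph{Step 2.} Apply Lemma \ref{L:marker}, using the factors $V$ and $B_{\eta'/4}$ of $C'$. From now on we work over $Y=K'\times C'$, with the new coordinates. Lemma \ref{L:key} gives a copy $k=\mathbf k(\hat v,v')$ of $K$ as a factor of $C'$. Let $S=S_q$, computed from $k$.

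Use the second uniform family of $K'$ to open sites with probability $2q'$. Let $S''$ consist of the open sites which have no other open site, and no point of $S\cup S'$, within distance $R_0$. By the restriction on $q$,
\[(4/3-o(1))q'\leq\delta(S'')\leq2q'.\]
So $\eta''=\eta(S'')$ satisfies $\eta'<\eta''<t$ for large $N$, and $\eta''\to0$.

\emph{Step 3.} The set $S'$ may come close to $S$, so we exchange it for $S''$. Two applications of Lemma \ref{L:split} give
\[W_{S'}\cong W_{S'\cup S''}\times B_{\eta'}\times B_{\eta''-\eta'}\cong W_{S''}\times B_{\eta''-\eta'}.\]

\emph{Step 4.} Write $B_t=\prod_{j\geq1}B_{2^{-j}t}$, with the product topology. Choose a decomposition $B_t=B_{t-\eta''}\times B_{\eta''}$ whose first factor contains the first $j_N$ factors of this product, where $j_N\to\infty$. By Lemma \ref{L:split},
\begin{align*}
W_{S''}&\cong W_{S\cup S''}\times B_{\eta-t}\times B_t\\
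&=(W_{S\cup S''}\times B_{\eta''})\times B_{\eta-t}\times B_{t-\eta''}\cong W_S\times B_{\eta-t}\times B_{t-\eta''}.
\end{align*}
In the first line we identify the bits on $S$ with $B_{\eta-t}\times B_t$ by the same map, over $(k,b|_S)$, that $\Theta$ uses.

\emph{Step 5.} Apply $\Psi$, with key $k$, to $W_S\times B_{\eta-t}$. We have now reached
\[K'\times B_{h-t}\times B_{t-\eta''}\times\big[C'\times B_{\eta''-\eta'}\times B_{\eta'/4}\big].\]
The bracket is a Bernoulli shift of entropy $\eta''$. Identify it with the missing factor $B_{\eta''}$ of $B_t$, and apply the map (c) of $\Theta$. This defines $\Theta_N$ and its output $\omega$. The reserve was not used until this last identification, which does not involve $K'$. So $\Theta_N$ is admissible. Note that $k$ is a function of $\omega$.

To compare $\Theta_N$ with $\Theta$, take the output of Step 4 and fill the missing factor $B_{\eta''}$ with an independent copy instead. This gives a point of $W_S\times B_{\eta-t}\times B_t$ with the product law. Let $\tilde c$ be the corresponding bits on $S$. Undoing (a) gives a point $(k,\tilde x)$ with the law of $K\times X$. Put $\Theta(k,\tilde x)=(k,\tilde\omega)$. Then $(\tilde x,\tilde\omega)$ has law $\mu_\Theta$ for every $N$.

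Write $\approx$ to mean that the distance between two variables tends to $0$ in probability. By Lusin's theorem, a fixed Borel map preserves $\approx$ between variables which both have a fixed law. The three points of $B_t$ which occur, in Step 4, in Step 5 and in the comparison, agree in their first $j_N$ factors. Hence
\[\omega\approx\tilde\omega,\qquad c\approx\tilde c,\]
where $c$ denotes the bits on $S$ produced in Step 4.

We claim that also $x\approx\tilde x$. Let $z''$, $z$ and $z^*$ be the points of $\T^I$ in $W_{S''}$, $W_{S\cup S''}$ and $W_S$ respectively. By \eqref{E:merge} and (N2), splitting or merging along $S'$ or $S''$ moves the point by an amount $\approx0$, since these sets have density tending to $0$. Together with Lemma \ref{L:marker}(i), this gives $z''\approx x$ and $z^*\approx z$. Again by \eqref{E:merge},
\begin{align*}
z_1&=z+A_b^{-1}c,&z''&=z_1-A_{b|S''}^{-1}\big(\{Az_1\}|_S\big),\\
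\tilde z_1&=z^*+A_{b|S}^{-1}\tilde c,&\tilde x&=\tilde z_1-A^{-1}\big(\{A\tilde z_1\}|_S\big).
\end{align*}
By (N1) and (N2), $z_1\approx\tilde z_1$. The law of $(k,\tilde z_1)$ does not depend on $N$. By \eqref{E:generic}, it gives no mass to the discontinuities of the fractional parts on $S$. So $\{Az_1\}|_S\approx\{A\tilde z_1\}|_S$, and therefore $\tilde x\approx z''\approx x$.

It follows that $\mu_{\Theta_N}\to\mu_\Theta$. Now let $\varphi\in C(B_h)$ and $\eps>0$. The variable $\varphi(\tilde\omega)$ is a fixed function of $(k,\tilde x)$. So it is within $\eps$ in $L^2$ of $\varphi_0(k,\tilde x)$, for a continuous $\varphi_0$ independent of $N$. By Lemma \ref{L:key},
\[\varphi(\omega)\approx\varphi(\tilde\omega),\qquad\varphi_0(k,\tilde x)\approx\varphi_0(\hat{\mathbf k}(x),x).\]
Thus $\limsup_N\operatorname{dist}(\varphi,L^2(X))\leq\eps$. Similarly, for $\varphi'\in C(X)$, the variable $\varphi'(\tilde x)$ is within $\eps$ of $\varphi_0'(k,\tilde\omega)$ for a fixed continuous $\varphi_0'$. We have $\varphi_0'(k,\tilde\omega)\approx\varphi_0'(k,\omega)$, and the latter is a function of $\omega$.
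\end{proof}

\subsection{Proof of Theorem \ref{T:main} and its corollaries}\label{S:apps}

\begin{proof}[Proof of Theorem \ref{T:main} for groups of finite rank]
Let $\mathcal J$ be the weak closure of the set of joinings $\mu_\Theta$ with $\Theta$ admissible. It is a compact metrizable space, and it is nonempty by Proposition \ref{P:adm}. For $\varphi\in C(B_h)$ and $\eps>0$, consider
\[\{\mu\in\mathcal J:\operatorname{dist}_{L^2(\mu)}(\varphi,L^2(X))<\eps\}.\]
This set is open, because the distance is the infimum of $\|\varphi-\varphi'\|_{L^2(\mu)}$ over $\varphi'\in C(X)$. It is dense by Proposition \ref{P:step}. The same holds with $X$ and $B_h$ exchanged. Let $\varphi$ run through countable dense sets, and let $\eps\to0$. The Baire category theorem gives a joining $\mu$ for which $L^2(X)=L^2(B_h)$ inside $L^2(\mu)$. Such a joining is the graph of an isomorphism $X\cong B_h$.
\end{proof}

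\begin{proof}[Proof of Corollary \ref{C:coind}, and of Theorem \ref{T:main} for infinite rank]
The entries of $f$ are supported in a nonabelian free subgroup $G_0$ of finite rank. Restricting the coefficients of $f^{-1}$ to $G_0$ gives an inverse in $M_n(\ell^1(G_0))$, and the determinant of $f$ is the same over $G_0$ and over $G$. The equations of $X_f$ on different cosets $gG_0$ involve disjoint sets of coordinates. So $X_f$, with Haar measure, is the product over the cosets of copies of the corresponding $G_0$-action. Apply the translates of the isomorphism for $G_0$ on all cosets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:class}]
Bernoulli shifts of $G$ are classified by base entropy \cite{Orn,Stepin,BowSof}, which gives (i). The Rokhlin entropy of a Bernoulli shift is at most its base entropy. It is at least its sofic entropy, and this equals the base entropy \cite{BowSof}. This gives (ii).
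\end{proof}

\end{document}
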